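\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathcal{F}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sign}{sign}

\title{Convex equipartitions beyond prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $n$ is a prime power, every convex body in $\rr^d$ can be cut into $n$ convex parts of equal volume that also equalize $d-1$ given continuous functionals. The generalized Nandakumar--Ramana Rao conjecture asserts that this holds for all $n$. We disprove it for every $n$ that is not a prime power and every convex body of dimension at least $4n-3$. In dimension at least $2n^3$, the functionals can be taken to be weighted perimeters.

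The proofs turn equivariant maps without zeros into geometric counterexamples. The same method shows that Ramos' conjecture on equipartitions by $k$ hyperplanes fails for every $k\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

A mass partition theorem guarantees that measures or other geometric quantities can be shared fairly among regions of a prescribed kind. The usual proof encodes the unfairness of a partition in an equivariant \emph{test map} and shows that every map with the same symmetries has a zero \cite{RS22}. For some values of the parameters this last step is false. It is then unclear whether the theorem fails or only its proof, since test maps form a very small class of equivariant maps.

A prominent example is the question of Nandakumar and Ramana Rao \cite{NR12}, who asked whether every convex polygon can be cut into $n$ convex parts of equal area and equal perimeter. A \emph{convex body} is a compact convex set with non-empty interior. A \emph{convex partition} of a convex body $K$ is a tuple $(C_1,\dots,C_n)$ of convex bodies with disjoint interiors and union $K$. We always assume $n\ge2$. After B\'ar\'any, Blagojevi\'c, and Sz\H{u}cs solved the case $n=3$ \cite{BBS10}, the following general result was obtained \cite{KHA14,BZ14}.

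\begin{theorem}[Karasev, Hubard, Aronov 2014; Blagojevi\'c, Ziegler 2014]\label{thm:known}
Let $n$ be a prime power, $K\subset\rr^d$ a convex body, and $\mu$ an absolutely continuous probability measure on $K$. Let $\varphi_1,\dots,\varphi_{d-1}$ be real functionals on convex bodies, continuous in the Hausdorff metric. Then $K$ has a convex partition such that
\[
\mu(C_1)=\dots=\mu(C_n)\quad\text{and}\quad \varphi_a(C_1)=\dots=\varphi_a(C_n)\quad\text{for }a=1,\dots,d-1.
\]
\end{theorem}

The statement that the conclusion holds for all $n$ is known as the \emph{generalized Nandakumar--Ramana Rao conjecture} (see, e.g., \cite{BS23}). Blagojevi\'c and Ziegler showed that the topological obstruction behind Theorem \ref{thm:known} vanishes if $n$ is not a prime power \cite{BZ14}. Nevertheless, the conjecture is true in important cases. If the functionals are measures, one can divide by one prime factor of $n$ at a time \cite{Sob12,KHA14}. Sober\'on and Takahashi use this subdivision to cut a $1/n$ fraction of $d+1$ measures with few half-spaces, and ask whether the dependence of their bound on the factorization of $n$ can be removed \cite[Section 6]{ST21}. Akopyan, Avvakumov, and Karasev extended the subdivision argument to allow one non-additive functional, which proves the conjecture in the plane \cite{AAK18}.

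Our main result is that the hypothesis on $n$ in Theorem \ref{thm:known} is necessary. To our knowledge, no counterexample was known for any $n$ or $d$.

\begin{theorem}\label{thm:main}
Suppose that $n$ is not a prime power and $d\ge4n-3$. Let $K\subset\rr^d$ be a convex body and $\mu$ an absolutely continuous probability measure on $K$. There are polynomials $f_1,\dots,f_{d-1}$ on $\rr^d$ such that no convex partition of $K$ into $n$ parts equalizes $\mu$ and all the functionals
\[
\varphi_a(C)=f_a\Big(n\int_C x\,d\mu(x)\Big),\qquad a=1,\dots,d-1.
\]
\end{theorem}

The first instance has six parts in $\rr^{21}$. These functionals depend only on the centroid of a part. One might hope that the conjecture survives for functionals that resemble the perimeter, but it does not. For a smooth function $\Phi$ on $\rr^d\times S^{d-1}$, define the \emph{weighted perimeter}
\[
\Per_\Phi(C)=\int_{\partial C}\Phi(x,\nu_C(x))\,d\mathcal H^{d-1}(x),
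\]
where $\nu_C$ is the outer unit normal. These functionals are continuous valuations \cite[Section 4.2]{Sch14}, and $\Phi=1$ gives the surface area.

\begin{theorem}\label{thm:perimeters}
Suppose that $n$ is not a prime power and $d\ge2n^3$. For every convex body $K\subset\rr^d$ there are smooth positive weights $\Phi_1,\dots,\Phi_{d-2}$, as close to $1$ as we wish, such that no convex partition of $K$ into $n$ parts equalizes the volume, the surface area, and $\Per_{\Phi_1},\dots,\Per_{\Phi_{d-2}}$.
\end{theorem}

We prove these theorems in Sections \ref{sec:centroids} and \ref{sec:perimeters}. They parallel the disproof of the topological Tverberg conjecture \cite{Fri15}, which rests on \"Ozaydin's equivariant maps \cite{Oza87} and on the Whitney trick of Mabillard and Wagner \cite{MW15}. Our passage from topology to geometry, described in Section \ref{sec:replacement}, is different. We start with an equivariant map without zeros and replace its components by test maps, one at a time. Each new component only has to be controlled on the zero set of the others, which is small. This idea comes from the removal of singularities of Gromov and Eliashberg \cite{GE71}; see also \cite{Szu82}.

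The method also applies to the Gr\"unbaum--Hadwiger--Ramos problem. Let $\Delta(j,k)$ be the least $d$ such that, for any $j$ finite absolutely continuous measures in $\rr^d$, there are $k$ hyperplanes that cut each measure into $2^k$ equal parts. Ramos proved that $\Delta(j,k)\ge\lceil j(2^k-1)/k\rceil$ and conjectured equality \cite{Ram96}. Counterexamples were recently found by Sober\'on for $(j,k)=(1,4)$ \cite{Sob26} and by Frick for $k=2$ \cite{Fri26}. In Section \ref{sec:hyperplanes} we find infinitely many for each $k\geq 3$.

\begin{theorem}\label{thm:ramos}
Let $k\ge3$. For every sufficiently large $j$ such that $j(2^k-1)/k$ is an integer, we have $\Delta(j,k)>j(2^k-1)/k$.
\end{theorem}

Section \ref{sec:remarks} discusses the cases that remain open.

\section{Replacing equivariant maps by test maps}\label{sec:replacement}

Let $G$ be a finite group acting on a compact space $X$. All maps are continuous and all representations are real and finite-dimensional.

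\begin{definition}
Let $R$ be a representation of $G$ and $\ff$ a linear space of equivariant maps $X\to R$. A closed invariant set $Z\subset X$ is \emph{flexible} for $\ff$ if the existence of an equivariant map $Z\to R\setminus\{0\}$ implies that some member of $\ff$ has no zero in $Z$.
\end{definition}

In our applications, $\ff$ consists of the test maps of a single functional or a single signed measure.

\begin{lemma}\label{lem:replace}
For $a=1,\dots,t$, let $g_a:X\to R_a$ be an equivariant map to a representation and $\ff_a$ a linear space of equivariant maps $X\to R_a$. Suppose that $g_1,\dots,g_t$ have no common zero, and that the following holds for each $a$.
\begin{itemize}
\item[$(*)$] Given $h_b\in\ff_b+\rr g_b$ for all $b\ne a$, there are arbitrarily small maps $F_b\in\ff_b$ such that the common zero set of the maps $h_b+F_b$, $b\neq a$, is flexible for $\ff_a$.
\end{itemize}
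Then there are members of $\ff_1,\dots,\ff_t$, one from each, with no common zero.
\end{lemma}

\begin{proof}
Start with $h_b=g_b$ for all $b$. Suppose that the maps $h_b\in\ff_b+\rr g_b$ have no common zero and that $h_b\in\ff_b$ for $b<a$. By compactness, both properties survive a sufficiently small perturbation as in $(*)$. We may therefore assume that the common zero set $Z$ of the maps $h_b$, $b\ne a$, is flexible for $\ff_a$. The map $h_a$ has no zero in $Z$, so we can replace it by a member of $\ff_a$ with no zero in $Z$. We do this for $a=1,\dots,t$.
\end{proof}

We verify $(*)$ with a standard dimension count. Below, $M$ is a finite disjoint union of smooth manifolds, and $\dim_xM$ is the dimension of the one containing $x$.

\begin{lemma}\label{lem:generic}
Let $E$ be a separable Fr\'echet space. Let $\Psi:M\times E\to\rr^N$ be a continuous map, locally Lipschitz in $x$ for each fixed $e$, of the form $\Psi(x,e)=\Psi(x,0)+A_xe$ with $A_x$ linear. Every neighborhood of $0$ in $E$ contains an element $e$ such that $\Psi(x,e)\ne0$ at all points $x$ with $\operatorname{rank}A_x>\dim_xM$.
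\end{lemma}

\begin{proof}
Choose $e_1,e_2,\ldots$ with dense linear span, tending to zero so quickly that $e(\tau)=\sum\tau_ie_i$ converges uniformly for $\tau\in[0,1]^{\mathbb N}$ and stays in the given neighborhood. Let the $\tau_i$ be independent and uniformly distributed.

Suppose that $A_{x_0}$ has rank at least $r=\dim_{x_0}M+1$. Some $r$ of the vectors $e_i$ and some $r$ coordinates of $\rr^N$ give a minor of $A_x$ that is invertible in a neighborhood $O$ of $x_0$. Fix the coefficients of all other vectors. For $x\in O$, the equation $\Psi(x,e(\tau))=0$ determines the remaining $r$ coefficients as a locally Lipschitz function of $x$. The image of this function has measure zero in $\rr^r$. By Fubini's theorem, there is almost surely no zero in $O$. Countably many such neighborhoods cover all the points in question.
\end{proof}

\section{Equipartitions with functions of the centroid}\label{sec:centroids}

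The symmetric group $\Sigma_n$ acts on $W=\{y\in\rr^n:\sum y_i=0\}$ by permuting coordinates. Let $\pi:\rr^n\to W$ be the orthogonal projection, so $\pi(y)=0$ exactly when $y_1=\dots=y_n$. The arithmetic of $n$ enters only through the following extension of \"Ozaydin's theorem.

\begin{theorem}[Avvakumov, Karasev, Skopenkov 2023 \cite{AKS23}]\label{thm:aks}
If $n$ is not a prime power, every finite simplicial complex with a free simplicial action of $\Sigma_n$ admits an equivariant map to $(W\oplus W)\setminus\{0\}$.
\end{theorem}

\begin{lemma}\label{lem:start}
Suppose that $n$ is not a prime power and $t\ge2$. Let $X\subset(\rr^d)^n$ be a compact invariant set of tuples of pairwise distinct points. There are smooth equivariant maps $g_1,\dots,g_t:(\rr^d)^n\to W$ with no common zero in $X$.
\end{lemma}

\begin{proof}
For small $\delta>0$, the set $X$ lies in the compact polyhedron given by $\|c_i\|_\infty\le1/\delta$ and $\|c_i-c_j\|_\infty\ge\delta$ for $i\neq j$. The action on this polyhedron is free. Take the two components of the map from Theorem \ref{thm:aks}, approximate them by polynomials, and average over $\Sigma_n$. Let the other $t-2$ maps be zero.
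\end{proof}

Let $\mathcal Q$ be the space of convex partitions of $K$ into $n$ parts of $\mu$-measure $1/n$, with the Hausdorff metric. As $\mu$ is absolutely continuous, $\mu(C)$ and $\int_Cx\,d\mu$ are continuous functions of a compact convex set $C\subset K$, and convex sets of positive measure have interior points. By Blaschke's selection theorem, $\mathcal Q$ is compact.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate so that $\int_Kx\,d\mu=0$. For a partition in $\mathcal Q$, the centroid $c_i=n\int_{C_i}x\,d\mu$ lies in the interior of $C_i$. Hence the tuples $(c_1,\dots,c_n)$ form a compact invariant subset $X$ of
\[
Y=\Big\{c\in(\rr^d)^n:\ \sum c_i=0,\ \ c_i\ne c_j\text{ for }i\ne j\Big\}.
\]
For $f\in C^\infty(\rr^d)$ define $Tf(c)=\pi(f(c_1),\dots,f(c_n))$, and let $\ff$ be the space of these maps. It suffices to find $d-1$ members of $\ff$ with no common zero in $X$, since we can then approximate the functions $f$ by polynomials. We apply Lemma \ref{lem:replace} with $t=d-1$, the maps from Lemma \ref{lem:start}, and $\ff_a=\ff$ for all $a$. We have to check $(*)$.

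Call a compact invariant set $Z\subset X$ \emph{separated} if any two tuples in $Z$ that have a point in common differ by a permutation. Such a set is flexible. Indeed, let $h:Z\to W\setminus\{0\}$ be equivariant and put
\[
f(c_i)=h(c)_i\qquad\text{for }c\in Z,\ 1\le i\le n.
\]
This is well defined because $Z$ is separated and $h$ is equivariant. It is continuous because $(c,i)\mapsto c_i$ is a quotient map from a compact space onto its image. We have $Tf=h$ on $Z$, so a smooth approximation of $f$ gives a member of $\ff$ with no zero in $Z$.

Now let $d-2$ smooth equivariant maps $h_b:Y\to W$ be given. For $1\le s\le n-1$, let $M_s$ be the set of pairs $(c,c')\in Y\times Y$ with exactly $n-s$ points in common. Once $c$ and the common points are chosen, the other $s$ points of $c'$ have a prescribed sum. Thus $M_s$ is a finite union of manifolds of dimension
\[
(n-1)d+(s-1)d=(n+s-2)d.
\]
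For $(c,c')\in M_s$, the values of a smooth function $f$ at the $n+s$ points involved are arbitrary. As the tuples overlap, $Tf(c)$ and $Tf(c')$ both vanish exactly when all these values are equal. Therefore $f\mapsto(Tf(c),Tf(c'))$ has rank $n+s-1$.

Apply Lemma \ref{lem:generic} on the union of the sets $M_s$, with $E=C^\infty(\rr^d)^{d-2}$ and
\[
\Psi\big((c,c'),(f_b)_b\big)=\big((h_b+Tf_b)(c),\ (h_b+Tf_b)(c')\big)_b.
\]
On $M_s$ the rank exceeds the dimension by
\[
(d-2)(n+s-1)-(n+s-2)d=d-2(n+s-1)\ge d-4(n-1)>0.
\]
So there are arbitrarily small $f_b$ for which no pair in any $M_s$ consists of common zeros of the maps $h_b+Tf_b$. Their common zero set in $X$ is separated, which proves $(*)$.
\end{proof}

\section{Equipartitions with weighted perimeters}\label{sec:perimeters}

A perimeter is not determined by the centroid, so we now have to count the degrees of freedom of arbitrary convex partitions. These need not be generalized Voronoi diagrams, and need not extend to partitions of $\rr^d$.

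Let $P=(C_1,\dots,C_n)$ be a convex partition of $K$. A \emph{wall} of $P$ is an intersection $C_i\cap C_j$ of dimension $d-1$. Separating the parts pairwise by hyperplanes shows that each $C_i$ is the intersection of $K$ with a polyhedron. Every facet of $C_i$ that meets $\inte K$ is a union of walls, and $C_i$ is cut out of $K$ by the hyperplanes of its walls. Let $L(C_i)$ be the linear span of the normals of these hyperplanes. It depends only on $C_i$ and $K$. We write $L(P)=\sum_iL(C_i)$.

\begin{lemma}\label{lem:rank}
Let $0\le m<n$ and $L_0=L(C_1)+\dots+L(C_m)$. Then
\[
\dim L(P)\le\dim L_0+n-m-1.
\]
In particular, $\dim L(P)\le n-1$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of hyperplanes that contain a wall. A \emph{flat} is an intersection of members of $\mathcal A$ that meets $\inte K$; this includes $\rr^d$. Take a smooth strictly convex function $\beta$ on $\inte K$ that tends to infinity at $\partial K$. After subtracting a linear function, we may assume the following.
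\begin{itemize}
\item[$(\dagger)$] If the minimizer of $\beta$ on a flat $F$ lies on $H\in\mathcal A$, then $F\subset H$.
\end{itemize}
Indeed, for $F\not\subset H$, the linear functions to be avoided have gradient $\nabla\beta(x)-y$ with $x\in F\cap H$ and $y\perp F$. These vectors form a smooth image of a manifold of dimension $d-1$.

Let $p_i$ minimize $\beta$ on $C_i\cap\inte K$, and let $z_i=\nabla\beta(p_i)$. We claim that
\begin{equation}\label{eq:span}
L(P)\subset\spn\{z_1,\dots,z_n\}.
\end{equation}
Otherwise there is a vector $w$ orthogonal to all $z_i$ and a wall that is not parallel to $w$. Call such walls \emph{transverse}. Let $x$ minimize $\beta$ on the union of the transverse walls, and put $z=\nabla\beta(x)$. We may assume $\langle z,w\rangle\le0$.

The tangent cones at $x$ of the parts containing $x$ form a partition of $\rr^d$. By the choice of $x$, every facet of these cones that is not parallel to $w$ lies in the half-space $\langle z,\cdot\rangle\ge0$. Suppose that a cone contains a vector $y$ with $\langle z,y\rangle<0$. The ray from $y$ in direction $w$ meets no such facet, so it stays in the cone. Hence the cone contains $w$. If $\langle z,w\rangle=0$, it contains $-w$ for the same reason.

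First assume $\langle z,w\rangle<0$. Then $x$ is none of the points $p_i$, so every cone contains such a vector $y$, and therefore contains $w$. This is impossible for the two cones on opposite sides of a transverse wall through $x$.

Now assume $\langle z,w\rangle=0$. Let $D$ be the union of the cones that do not contain the line $\rr w$. It is not empty, since $x$ lies on a transverse wall, and we have shown that $\langle z,\cdot\rangle\ge0$ on $D$. Let $F$ be the intersection of the members of $\mathcal A$ through $x$ that are parallel to $w$. The cones containing $\rr w$ are invariant under translations parallel to $F$, and hence so is $D$. It follows that $z\perp F$, so $x$ minimizes $\beta$ on $F$. But $x$ lies on the hyperplane of a transverse wall, which does not contain $F$. This contradicts $(\dagger)$ and proves \eqref{eq:span}.

Inside $\inte K$, each of $C_1,\dots,C_m$ is locally invariant under translations orthogonal to $L_0$. The same is then true of $C_{m+1}\cup\dots\cup C_n$. At the minimizer of $\beta$ on any of these $m+1$ sets, the gradient belongs to $L_0$. Thus $z_i\in L_0$ for at least $m+1$ indices $i$, and the lemma follows from \eqref{eq:span}.
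\end{proof}

For a tuple $P$ of $n$ convex bodies, write
\[
T\Phi(P)=\pi\big(\Per_\Phi(C_1),\dots,\Per_\Phi(C_n)\big)\in W.
\]

\begin{lemma}\label{lem:pairs}
Let $P$ and $P'$ be convex partitions of $K$ into $n$ parts that are not reorderings of each other. Suppose that $L(P)\cap L(P')\ne\{0\}$, and let $\rho=\dim(L(P)+L(P'))$. Then $\rho\le2n-3$, and the linear map $\Phi\mapsto(T\Phi(P),T\Phi(P'))$ has rank at least $\rho+1$.
\end{lemma}

\begin{proof}
We first show that the functionals $\Phi\mapsto\Per_\Phi(C)$, where $C$ runs over the distinct bodies that occur in $P$ or $P'$, are linearly independent. Suppose that
\begin{equation}\label{eq:relation}
\sum_ia_i\Per_\Phi(C_i)=\sum_jb_j\Per_\Phi(C'_j)\qquad\text{for all }\Phi.
\end{equation}
Take $\Phi(x,u)=\langle\xi(x),u\rangle$ for an arbitrary smooth vector field $\xi$. The divergence theorem gives $\sum a_i\mathbf 1_{C_i}=\sum b_j\mathbf 1_{C'_j}$ almost everywhere. Thus $a_i=b_j$ whenever the interiors of $C_i$ and $C'_j$ meet.

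If these interiors meet and $C_i\ne C'_j$, the boundary of one body meets the interior of the other. By symmetry, assume that $\partial C'_j$ meets $\inte C_i$. Choose $\Phi=\Phi(x)\ge0$ supported in $\inte C_i$ and positive at a point of $\partial C'_j$. The left side of \eqref{eq:relation} is zero, and the right side is a positive multiple of $a_i$. Hence $a_i=b_j=0$. So only common parts can have non-zero coefficients, and these agree on both sides. This proves independence.

Let $m<n$ be the number of common parts. If $m=0$, the rank is $2n-2$, while $\rho\le2n-3$ by Lemma \ref{lem:rank} and the hypothesis. If $m\ge1$, there are $2n-m$ distinct parts and the rank is $2n-m-1$. In this case apply Lemma \ref{lem:rank} to $P'$, listing the common parts first. Since $L_0\subset L(P)$, we obtain $\rho\le(n-1)+(n-m-1)=2n-m-2$.
\end{proof}

From now on, $\mathcal Q$ is the compact space of convex partitions of $K$ into $n$ parts of equal volume, and $\ff$ is the space of maps $T\Phi:\mathcal Q\to W$ with $\Phi$ smooth.

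\begin{lemma}\label{lem:flexible}
Let $Z\subset\mathcal Q$ be a closed invariant set such that $L(P)\cap L(P')=\{0\}$ whenever $P,P'\in Z$ lie in different orbits. Then $Z$ is flexible for $\ff$.
\end{lemma}

\begin{proof}
Let $h:Z\to W\setminus\{0\}$ be equivariant and let $P\in Z$. Choose $i$ with $h(P)_i>0$ and a point $x$ in the relative interior of a wall of $C_i$. Let $u$ be the outer unit normal of $C_i$ at $x$. Then $x\in\inte K$, and $C_i$ is the only part of $P$ that contains $x$ and has outer normal $u$ there.

We claim that $(x,u)$ has a neighborhood $O$ with the following property. If $P'\in Z$ and $C'_j$ has an outer unit normal $u'$ at a point $x'$ with $(x',u')\in O$, then $h(P')_j>0$. If not, compactness gives $P'\in Z$ and $j$ such that $h(P')_j\le0$ and $u$ is an outer normal of $C'_j$ at $x$. Then $u$ is a combination of wall normals of $C'_j$, so $u\in L(P)\cap L(P')$. Hence $P'$ is a reordering of $P$ and $C'_j=C_i$. Equivariance gives $h(P')_j=h(P)_i>0$, a contradiction.

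Choose a smooth $\Phi_P\ge0$ supported in $O$ and positive at $(x,u)$. The continuous function
\[
\langle h(P'),T\Phi_P(P')\rangle=\sum_jh(P')_j\Per_{\Phi_P}(C'_j)
\]
is non-negative on $Z$ and positive at $P'=P$. By compactness, some finite sum $\Phi$ of these weights satisfies $\langle h,T\Phi\rangle>0$ on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perimeters}]
Lemma \ref{lem:start} gives equivariant maps $g_1,\dots,g_{d-2}$ with no common zero in $\mathcal Q$, each a smooth function of the centroids of the parts. These maps, like the maps $T\Phi$, are defined on all $n$-tuples of convex bodies. We verify $(*)$ with $\ff_a=\ff$ for all $a$.

Let $(P,P')$ be a pair as in Lemma \ref{lem:pairs}. Its walls lie in $q\le n(n-1)$ distinct hyperplanes, which we orient. Each of the $2n$ parts is the intersection of $K$ with some of the associated half-spaces. Record the numbers $q$ and $\rho$ and the lists of half-spaces used. There are finitely many possible records.

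For each record, consider all $q$-tuples of distinct oriented hyperplanes that meet $\inte K$, whose normals span a space of dimension $\rho$, and for which the lists define $2n$ convex bodies. We do not ask these bodies to form partitions. Choosing first the span and then the hyperplanes, we see that such tuples form a manifold $M$ of dimension $\rho(d-\rho)+q\rho$.

The centroids and weighted perimeters of the $2n$ bodies are locally Lipschitz on $M$. Indeed, the hyperplanes are distinct and cross $\inte K$, so moving them by $\varepsilon$ changes each body by a set of volume $O(\varepsilon)$. It changes each facet, up to a motion of size $O(\varepsilon)$, and each portion of $\partial K$ by a set of area $O(\varepsilon)$.

Given $d-3$ maps $h_b\in\ff+\rr g_b$, apply Lemma \ref{lem:generic} on the union of these manifolds to
\[
\Psi=\big((h_b+T\Phi_b)(P),\ (h_b+T\Phi_b)(P')\big)_b,
\]
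with the weights $\Phi_b$ as parameters. At a point that represents a pair as in Lemma \ref{lem:pairs}, the rank exceeds the dimension by at least
\begin{align*}
(d-3)(\rho+1)-\rho(d-\rho)-q\rho&=d-q\rho+(\rho^2-3\rho-3)\\
&\ge 2n^3-n(n-1)(2n-3)-5>0.
\end{align*}
After an arbitrarily small perturbation, the common zero set in $\mathcal Q$ therefore contains no such pair. It is flexible by Lemma \ref{lem:flexible}, so $(*)$ holds.

Lemma \ref{lem:replace} gives smooth functions $\Theta_1,\dots,\Theta_{d-2}$ such that no partition in $\mathcal Q$ equalizes all $\Per_{\Theta_a}$. We may take them to have compact support. Put $\Phi_a=1+\varepsilon\Theta_a$ for a small $\varepsilon>0$. A partition that equalizes the surface area and all $\Per_{\Phi_a}$ also equalizes all $\Per_{\Theta_a}$, so it does not belong to $\mathcal Q$.
\end{proof}

\section{Equipartitions with hyperplanes}\label{sec:hyperplanes}

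In this section $k\ge3$ is fixed, $j$ is large, and $d=j(2^k-1)/k$ is an integer. Following Sober\'on \cite{Sob26}, we perturb a Gaussian measure. This reduces the problem to the Stiefel manifold $V$ of orthonormal $k$-frames in $\rr^d$, on which the group $G\subset O(k)$ of signed permutations acts freely.

For a Schwartz function $f$ on $\rr^d$, a frame $v\in V$, and a non-empty set $S\subset[k]$, put
\[
\chi_S(v,x)=\prod_{i\in S}\sign\langle v_i,x\rangle,\qquad Tf(v)_S=\int f(x)\chi_S(v,x)\,dx.
\]
This defines a smooth equivariant map $Tf:V\to U$, where $U$ has a coordinate for each non-empty $S$. Permutations act on the sets $S$, and the $i$-th sign change negates the coordinates with $i\in S$. Equivalently, $U$ is the representation on functions of sum zero on the $2^k$ orthants of $\rr^k$.

Let $R_1\subset U$ be spanned by the coordinates with $|S|\ge3$, and let $R_2=\dots=R_j=U$. Let $\ff_a$ consist of the maps $Tf$ followed by the projection onto $R_a$. Note that
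\[
\sum_a\dim R_a=j(2^k-1)-\binom{k+1}{2}=\dim V.
\]

\begin{lemma}\label{lem:euler}
For large $j$, there are smooth equivariant maps $g_a:V\to R_a$, $a=1,\dots,j$, with no common zero.
\end{lemma}

\begin{proof}
We need a nowhere zero section of the bundle with fiber $\bigoplus R_a$ over the closed connected manifold $V/G$. Its rank equals the dimension, so the only obstruction is the twisted Euler class. This class has order at most two, as the bundle has a summand of odd rank. It lies in a top cohomology group that is either $\zz$, or $\zz_2$ and detected modulo two. It therefore suffices to prove that $\omega^{j-1}$ vanishes on $V/G$, where $\omega\in H^*(BG;\zz_2)$ is the top Stiefel--Whitney class of $U$.

Let $D\subset G$ be the group of sign changes, with $H^*(BD;\zz_2)=\zz_2[x_1,\dots,x_k]$. The restriction of $\omega$ to $D$ is the Dickson polynomial
\[
\delta=\prod_{S\ne\emptyset}\ \sum_{i\in S}x_i=\sum_{\sigma\in\Sigma_k}x_{\sigma(1)}x_{\sigma(2)}^2\cdots x_{\sigma(k)}^{2^{k-1}}.
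\]
Being symmetric, $\delta$ defines a class on $BO(k)$, and hence on $BG$.

We claim that $\omega^2=\omega\delta$. A Sylow $2$-subgroup of $G$ is a product of iterated wreath products of $\zz_2$. By a theorem of Quillen \cite[Section 3]{Qui71}, a class in $H^*(BG;\zz_2)$ is therefore zero if it restricts to zero on each elementary abelian $2$-subgroup $A$. If $A$ fixes a non-zero vector of $U$, then $\omega|_A=0$. Otherwise $A$ is transitive on the orthants. Diagonalizing $A$, we see that it has order exactly $2^k$, is generated by reflections, and acts freely on the orthants. A reflection in $G$ that is not a sign change fixes an orthant. Hence $A=D$, where $\omega=\delta$. This proves the claim, and so $\omega^{j-1}=\omega\delta^{j-2}$.

We finish with the calculation used in \cite{MVZ06}. Write $j-2=2^m+r$ with $0\le r<2^m$. Every monomial of $\delta^{2^m}\delta^r$ has an exponent at least
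\[
2^{m+k-1}+r\ge\tfrac12(2^{k-1}+1)(j-2).
\]
This is at least $d$ for large $j$, because $(2^{k-1}+1)/2>(2^k-1)/k$ when $k\ge3$. As $x_i^d=0$ on the flag manifold $V/D$, the class $\delta^{j-2}$ vanishes there. The cohomology of the Grassmannian $V/O(k)$ injects into that of $V/D$. Thus $\delta^{j-2}$ vanishes on $V/O(k)$, and hence on $V/G$.
\end{proof}

Let $L(v)$ be the linear span of a frame $v$. We call a closed invariant set $Z\subset V$ \emph{skew} if $L(v)\cap L(v')=\{0\}$ whenever $v,v'\in Z$ lie in different orbits.

\begin{lemma}\label{lem:fourier}
If $Z$ is skew, every equivariant map $h:Z\to U$ is a uniform limit of maps $Tf$. In particular, $Z$ is flexible for each $\ff_a$.
\end{lemma}

\begin{proof}
Fix $l\in[k]$. We find $f$ such that, on $Z$, the coordinate $(Tf)_S$ approximates $h_S$ for $|S|=l$ and vanishes for $|S|<l$. The lemma follows by applying this to the remaining error for $l=1,\dots,k$ in turn.

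Take a continuous odd function $\psi$ supported in $1\le|s|\le2$ with $\int\psi(s)\,ds/s=1$. For $v\in Z$ and $|S|=l$, set
\[
\phi_0\Big(\sum_{i\in S}s_iv_i\Big)=h(v)_S\prod_{i\in S}\psi(s_i).
\]
Skewness and equivariance make this well defined. The map $(v,S,s)\mapsto\sum s_iv_i$ is proper, so $\phi_0$ is a continuous function on a closed subset of $\rr^d$. Its support is compact. By skewness, the support is disjoint from the closed set $B$ of all such sums in which some $|s_i|$ lies outside $(1/2,3)$. By extending and smoothing, we obtain $\phi\in C_c^\infty(\rr^d)$ that vanishes on $B$ and is within $\varepsilon$ of $\phi_0$ on the domain of $\phi_0$.

Let $f$ be the complex Schwartz function with $\int f(x)e^{\mathrm i\langle\xi,x\rangle}dx=(\pi\mathrm i)^l\phi(\xi)$. The integrals $\int_{1/r<|s|<r}e^{\mathrm ist}\,ds/s$ are uniformly bounded and tend to $\pi\mathrm i\sign t$ as $r\to\infty$. Therefore
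\[
Tf(v)_S=(\pi\mathrm i)^{l-|S|}\lim_{r\to\infty}\int_{1/r<|s_i|<r}\phi\Big(\sum_{i\in S}s_iv_i\Big)\prod_{i\in S}\frac{ds_i}{s_i}.
\]
For $v\in Z$ and $|S|<l$, the argument of $\phi$ lies in $B$ and the integral vanishes. For $|S|=l$, the value is within $(2\log6)^l\varepsilon$ of $h(v)_S$. The real part of $f$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:skew}
For large $j$, the maps $g_a$ and the spaces $\ff_a$ satisfy $(*)$.
\end{lemma}

\begin{proof}
Consider frames $v,v'$ in different orbits whose spans meet non-trivially. Let $s\in\{0,\dots,k-1\}$ be the number of vectors they share up to sign. For given $s$, these pairs lie in finitely many submanifolds of $V\times V$ of codimension at least
\[
\kappa_0=d-2k+1,\qquad \kappa_s=sd-\binom{s+1}2\quad(s\ge1).
\]

Take all functions $\chi_S(v,\cdot)$, together with those $\chi_S(v',\cdot)$ that involve an unshared vector. They are linearly independent. Indeed, if $v'_i$ is unshared, the jump of a linear relation across $(v'_i)^\perp$ shows that no $\chi_S(v',\cdot)$ with $i\in S$ occurs in it. The functions $\chi_S(v,\cdot)$ that remain are distinct characters of $\{\pm1\}^k$.

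Evaluation of $\ff_b$ at $(v,v')$ thus has rank at least $2\dim R_b-(2^s-1)$. Summing over $b\ne a$ gives rank at least $2\dim V-2^{k+1}-j(2^s-1)$. This exceeds $2\dim V-\kappa_s$ for large $j$, since $d=j(2^k-1)/k$ and $s(2^k-1)/k>2^s-1$ for $1\le s<k$. By Lemma \ref{lem:generic}, an arbitrarily small perturbation makes the common zero set skew. Now apply Lemma \ref{lem:fourier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ramos}]
Lemma \ref{lem:replace} gives $f_1,\dots,f_j$ such that no $v\in V$ satisfies
\begin{equation}\label{eq:frames}
Tf_1(v)_S=0\ \text{ for all }|S|\ge3,\qquad Tf_a(v)=0\ \text{ for all }a\ge2.
\end{equation}
This property is stable under small changes in $L^1$, so we may assume that the $f_a$ are smooth with compact support. Let $\gamma$ be the standard Gaussian density. For small $\varepsilon>0$, the densities
\[
\gamma+\varepsilon f_1,\qquad \gamma+\varepsilon f_1+\varepsilon f_a\quad(2\le a\le j)
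\]
are positive. Suppose that they have a common equipartition for arbitrarily small $\varepsilon$, by hyperplanes $\langle u_i,x\rangle=c_i$ with $|u_i|=1$. Write
\[
I_S(f)=\int f(x)\prod_{i\in S}\sign(\langle u_i,x\rangle-c_i)\,dx.
\]
For all non-empty $S$ we have $I_S(\gamma)=-\varepsilon I_S(f_1)=O(\varepsilon)$, and $I_S(f_a)=0$ for $a\ge2$.

The sets of size one give $c_i=O(\varepsilon)$. Since $I_{\{i,i'\}}(\gamma)=\frac2\pi\arcsin\langle u_i,u_{i'}\rangle+O(\varepsilon)$, the sets of size two give $\langle u_i,u_{i'}\rangle=O(\varepsilon)$ for $i\ne i'$. For $|S|\ge3$, the number $I_S(\gamma)$ is a smooth function of these offsets and inner products near zero. It vanishes when at most one of them is non-zero, since some factor then has mean zero and is independent of the others. Thus $I_S(\gamma)=O(\varepsilon^2)$ and $I_S(f_1)=O(\varepsilon)$. Any limit point of $(u_1,\dots,u_k)$ as $\varepsilon\to0$ is a frame that satisfies \eqref{eq:frames}, a contradiction.

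Equipartitions pull back under projections, so their failure in $\rr^d$ implies $\Delta(j,k)>d$.
\end{proof}

\section{Remarks and open problems}\label{sec:remarks}

Lemma \ref{lem:pairs} locates the difference between perimeters and measures. Suppose that two parts have a convex union, and that we cut this union in a new way. For a measure, the sum of the values on the two parts does not change, and the rank in the lemma drops by one. This relation is what drives the subdivision arguments in \cite{Sob12,KHA14,ST21}. A weighted perimeter also detects the new wall, so it satisfies no such relation.

Our dimension counts require $d$ to grow with $n$. For $n$ not a prime power, Theorem \ref{thm:main} and \cite{AAK18} leave open the range $3\le d\le4n-4$.

\begin{question}
Does the conclusion of Theorem \ref{thm:known} hold for six parts in $\rr^3$?
\end{question}

The weights in Theorem \ref{thm:perimeters} depend on position and direction, and they are chosen after $K$. Our method does not decide the case of a fixed classical list of functionals.

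\begin{question}
Does every convex body in $\rr^d$ have, for every $n$, a convex partition into $n$ parts that equalizes all intrinsic volumes?
\end{question}

Lemma \ref{lem:euler} treats only the case of a single obstruction. Lemmas \ref{lem:fourier} and \ref{lem:skew} remain valid for large $j$ if $d$ exceeds $j(2^k-1)/k$ by any fixed amount. To answer the next question affirmatively, it would therefore suffice to construct the corresponding equivariant maps on Stiefel manifolds.

\begin{question}
For fixed $k\ge3$, is $\Delta(j,k)-j(2^k-1)/k$ unbounded?
\end{question}

\end{document}
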